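# Restriction estimates for paraboloids of every signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We improve the known range of $L^p$ Fourier extension estimates for every hyperbolic paraboloid in $\mathbb R^d$, $d\ge4$. For minimal signature we reach $p>2+3.508/d+O(d^{-2})$. For the elliptic paraboloid we reach $p>2+2.507/d+O(d^{-2})$. The main tool is an entropy inequality that iterates the Katz–Tao sums–differences arguments on sparsely shaded tubes.

## 1. Results

Let $d=n+1\ge4$, $0\le m\le n/2$, and $Q(\xi)=\xi_1^2+\dots+\xi_{n-m}^2-\xi_{n-m+1}^2-\dots-\xi_n^2$. For $f$ supported in $B^n(0,2)$ put
$$Ef(x,t)=\int f(\xi)e^{2\pi i(x\cdot\xi+tQ(\xi))}\,d\xi .$$
We say that $\mathrm R(\Gamma)$ holds if
$$\|Ef\|_{L^p(B_R)}\le C_\epsilon R^\epsilon\|f\|_p\qquad\text{for all } p\ge 2+\frac4\Gamma,\ R\ge1,\ \epsilon>0 .$$
By $\epsilon$-removal [17], the global estimate then holds for $p>2+4/\Gamma$. The Stein–Tomas theorem gives $\Gamma=n$, and the restriction conjecture is $\Gamma=2n$.

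### Previous results

To my knowledge, the best results are the following. (For $d=3$, which we do not treat, see [8].)

- Barron [1] proved $\mathrm R(n+1)$, that is $p\ge 2(d+2)/d$, when $m\le d/2-1$. For even $d$ this is due to Bourgain and Guth [6].
- Hickman and Iliopoulou [10] obtained $\Gamma=n-m+\lceil n/2\rceil$. This is the record for even $d$ and $m\ge1$.
- For odd $d$ and $m=(d-3)/2$, Li [14] obtained $\Gamma=2(d^2-1)/(2d-1)<n+\frac32$.
- For odd $d$, Ballesta-Yagüe, Hickman and Roy [2], following [7], showed that a Kakeya maximal estimate at dimension $1+\sigma$ gives, in our notation, $\Gamma=n-m+\frac{2n\sigma}{n+2\sigma}$. The known maximal estimates [11, 12, 20, 21] have $\sigma\le0.586n+0.42$, so this is at most $n-m+0.543n+0.21$.
- For $m=0$, Wang and Wu [18] obtained $\Gamma=\frac{11n}7-\frac{18}{49}$. Better exponents are known for $d=4$ [3, 15], and for $5\le d\le 27$ and $d=29$ [19].

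### The new estimates

Define $s_n$ by

| $n$ | 3 | 4 | 5 | 6 | 7 | 8 | 9 |
|---|---|---|---|---|---|---|---|
| $s_n$ | 2.009 | 2.505 | 3.061 | 3.640 | 4.231 | 4.830 | 5.434 |

and
$$s_n=\max\{(2-\sqrt2)n+3-2\sqrt2,\ \ 0.596n-0.24\}\qquad(n\ge10).$$

**Theorem 1.** Let $n\ge3$ and $0\le m\le n/2$.

(a) $\mathrm R(n-m+s_n)$ holds.

(b) If $n\ge7$, then $\mathrm R(\Gamma)$ also holds with
$$\Gamma=2(n-m)+\frac{m-(\sqrt2-1)n}{c_n},\qquad c_n=\frac{7-2\sqrt2+(3-\sqrt2)/n}{4+2\sqrt2}.$$

The theorem has the following consequences.

1. Since $s_n>\max\{\frac{n+1}2,\,0.543n+0.21\}$, part (a) strictly improves the results above **for every $d\ge4$ and every $m\ge1$**.
2. For $m=\lfloor n/2\rfloor$, part (b) gives $p>2+3.508/d+O(d^{-2})$. The previous constant was $4$ for even $d$ and about $3.848$ for odd $d$.
3. In signature zero ($m=n/2$), the case left open in [1], part (b) goes beyond $2(d+2)/d$ for every odd $d\ge9$. For $d=5,7$ we improve the record but do not reach that exponent.
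4. For $m=0$, the Wang–Wu constant $28/11=2.545\ldots$ is lowered to $2.507$. The elliptic estimate is new at least for $d\ge30$.

Here are some thresholds for $p$, rounded up. Starred entries come from inserting [11, 21] into [2].

| $(d,m)$ | (4,1) | (5,1) | (5,2) | (6,2) | (7,3) | (8,3) | (9,4) |
|---|---|---|---|---|---|---|---|
| previous | 3 | 2.75 | 2.939* | 2.667 | 2.628* | 2.5 | 2.474* |
| new | 2.998 | 2.727 | 2.888 | 2.660 | 2.603 | 2.486 | 2.441 |

### Method and credit

We follow the Wang–Wu scheme [18], which combines refined decoupling with two-ends incidence bounds. It was adapted to mixed signature in [2]. Our incidence configurations come from the basic, advanced and Hausdorff-dimension arguments of Katz and Tao [12], written with entropy in the manner of Ruzsa [16].

There are two new points. First, the bush argument gives an angular non-concentration condition, (A) below, which passes to all subconfigurations. It lets us iterate indefinitely with a small loss in the shading density. Second, one of the resulting bounds is sublinear in the number of parallel tubes. Combined with a pointwise bound for sums of wave packets, this recovers part of the decoupling loss caused by the signature.

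For $d\ge5$, the only substantial result we quote is the decoupling theorem of [5]. For $d=4$ we also quote two Kakeya estimates, stated in Section 3.

## 2. An entropy inequality

Fix a small dyadic $\delta$ and a large constant $C_0=C_0(n)$, and put $\Delta=\log(1/\delta)$. A *line* is a map $\ell(t)=\ell(0)+tv_\ell\in\mathbb R^n$ with slope $|v_\ell|\le C_0$. A *point* is $x=(\bar x,t_x)\in\delta\mathbb Z^{n+1}$ with $0\le t_x<1$. They are *incident* if $|\bar x-\ell(t_x)|\le C_0\delta$.

Let $\mathcal I$ be a finite set of incident pairs. For $P,A\ge1$ and $n/2\le\kappa\le n$, consider two conditions.

- **(P)** Each dyadic $\delta$-cube contains the slopes of at most $P$ lines of $\mathcal I$.
- **(A)** For each point $x$ and each dyadic cube $\omega$ of side $\rho\delta\in[\delta,1]$, at most $A\rho^\kappa$ pairs $(\ell,x)\in\mathcal I$ have $v_\ell\in\omega$.

For a random pair $(\ell,x)$ with any law on $\mathcal I$, write
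$$N=H(\ell),\quad M=H(\ell\mid x),\quad L=H(x\mid\ell),\quad D=\Delta-L,$$
where $H$ is Shannon entropy. Thus $H(x)=N+L-M$.

Given $0<a\le\frac12$ and $0\le b\le n$, let $B$ be the supremum of $\Phi=M-aN-bD$ over all laws on $\mathcal I$. It is finite. Applying the definition to conditional laws gives, for every discrete variable $Z$,
$$H(\ell\mid x,Z)\le aH(\ell\mid Z)+b\big(\Delta-H(x\mid\ell,Z)\big)+B.\tag{1}$$

**Proposition 2.** Assume (P) and (A). Choose the parameters in one of two ways:

(i) $n\ge3$, $a=\sqrt2-1$, and $(\alpha,\beta)=(a,a^2)$;

(ii) $n\ge5$, $a=0.4030317\ldots$ is a root of $2a^3-2a^2-2a+1$, and $(\alpha,\beta)=\big(\frac{1-2a}{1-a},\frac{a^2}{1-a}\big)$.

Put $b=\alpha\kappa+\beta n$. Then for every $\epsilon>0$,
$$B\le\alpha\log A+\beta\log P+\epsilon\Delta+C_\epsilon .$$

### 2.1. The configuration

Suppose for now that all times lie in a dyadic interval of length $\eta\ge\delta$. Put
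$$r=\log(1/\eta),\quad u=D-r,\quad i=H(t_x)-L,\quad P_\eta=\log P+nr .$$
Then $L+u=\log(\eta/\delta)$, $\ i\le u$, $\ u\ge-C$, and $H(x\mid t_x)=N-M-i$.

Take a Markov chain
$$x_1-\ell_1-y_1-\ell_2-y_2-\ell_3-x_3$$
in which each adjacent line and point have the law of $(\ell,x)$. Attach further points $x_2$ to $\ell_2$ and $x_4$ to $\ell_3$, conditionally independently and with the same conditional law.

Let $t_j,\tau_j$ be the times of $x_j,y_j$, and let $v_j$ be the slope of $\ell_j$. In geometric formulas we shift the six times by $\delta/10,\dots,6\delta/10$ respectively, so that they are distinct. Let $\Lambda\ge1$ be the maximum of $\eta/|t-t'|$ over pairs of these points attached to the same $\ell_j$.

We write $\preceq$ and $\simeq$ for inequality and equality up to $O(1+\mathbb E\log\Lambda)$. A positive integer variable $J$ has $H(J)\le1+\log\mathbb EJ$. Hence, if $X$ has $O(\Lambda^CK)$ possible values once $Y$ and the dyadic size of $\Lambda$ are given, then $H(X\mid Y)\preceq\log K$. When $K=1$ we say that $Y$ *determines* $X$. For example, a line and a time determine the incident point.

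Put $e=(v_1,1)$ and
$$\theta=\frac{\tau_2-\tau_1}{t_2-\tau_1},\qquad k=(1-\theta)(t_1-\tau_1),\qquad z=y_2+ke,$$
$$\theta'=\frac{t_3-t_4}{t_3-\tau_2},\qquad k'=\theta'k,\qquad z'=x_4+k'e .$$
Substituting the incidence relations gives
$$z=(1-\theta)x_1+\theta x_2+O(\Lambda\delta),\qquad z'=\theta'z+(1-\theta')x_3+O(\Lambda\delta).\tag{2}$$

Let $[\cdot]$ denote rounding to the $\delta$-grid. Both $|k|$ and $|k'|$ lie in $[\Lambda^{-3}\eta,\Lambda^2\eta]$. So each of $(y_2,[z])$ and $(x_4,[z'])$ fixes $v_1$ to within $O(\Lambda^3\delta/\eta)$. By (P),
$$H(\ell_1\mid y_2,[z])\preceq P_\eta,\qquad H(\ell_1\mid x_4,[z'])\preceq P_\eta .\tag{3}$$

Define
$$w=H(\ell_1\mid x_1,y_1),\qquad G=H(y_1\mid x_1,x_2,\tau_1).$$
By (A), $w\preceq\log A+\kappa r$. The Markov property gives $H(x_1,y_1,x_2)=2(N+2L-w)-H(x)$. Subtracting $H(x_1,x_2,\tau_1)\le2H(x)+L+i$, we get
$$G\ge3M-N-2w-i.\tag{4}$$

### 2.2. Conditioning on $z$

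Let $Z=([z],\tau_1,\tau_2)$ and $\mathcal C=(\ell_1,y_1,\ell_2,y_2)$. Put $h=H([k]\mid\mathcal C)-L$, so that $h\preceq u$.

Given $\mathcal C$, the pair $(x_1,[k])$ determines $x_2$. Indeed, changing $t_2$ to $\tilde t_2$ changes $k$ by at least $\Lambda^{-2}|t_2-\tilde t_2|$. Since $(\mathcal C,[k])$ determines $Z$,
$$H(x_1\mid\ell_1,Z)\succeq H(x_1\mid\mathcal C,[k])\simeq H(x_1,x_2\mid\mathcal C,[k])=L-h.\tag{5}$$

By (2), $(x_1,x_2,\tau_1,\tau_2)$ determines $Z$. Also
$$I(\ell_1;\tau_2\mid x_1,x_2,\tau_1)\le H(\tau_2)-H(\tau_2\mid\ell_2)\simeq i.$$
Therefore
$$H(\ell_1\mid x_1,Z)\succeq H(\ell_1\mid x_1,x_2,\tau_1)-i\simeq H(y_1,\ell_1\mid x_1,x_2,\tau_1)-i=G+w-i .$$
By (3), $H(\ell_1\mid Z)\preceq H(y_2\mid Z)+P_\eta$. Applying (1) to $(\ell_1,x_1)$ gives
$$G+w-i\preceq aH(y_2\mid Z)+aP_\eta+b(D+h)+B.\tag{6}$$

Insert $H(y_2\mid Z)\le N-M-i$ and (4), and then use $i,h\preceq u$. This yields the *basic inequality*
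$$(3+a)M\preceq(1+a)N+w+aP_\eta+B+bD+(b+2-a)u.\tag{7}$$

### 2.3. Conditioning on $z'$

We now bound $H(y_2\mid Z)$ differently, by applying (1) to $(\ell_3,x_3)$ and $Z'=([z'],\tau_1,\tau_2,t_4)$. There are three entropies to estimate.

First, by (2), $(Z,x_3,t_4)$ determines $Z'$. Together with $\ell_3$ it determines $y_2$ and $x_4$. By the Markov property at $y_2$,
$$\begin{aligned}H(\ell_3\mid x_3,Z')&\succeq H(y_2,\ell_3,x_3,x_4\mid Z)-H(x_3,t_4)\\&\ge H(y_2\mid Z)+M+2L-H(x)-L-i\\&=H(y_2\mid Z)+2M-N-i .\end{aligned}$$

Second, the six points determine $Z'$, so $H(\ell_1\mid y_1,x_4,Z')\succeq w$. Since $(\ell_1,\tau_1)$ determines $y_1$, (3) gives $H(y_1\mid x_4,Z')\preceq P_\eta-w$. The triple $(y_1,y_2,x_4)$ has the same law as $(x_1,y_1,x_2)$. Hence
$$\begin{aligned}H(\ell_3\mid Z')&\le H(x_4\mid t_4)+H(y_1\mid x_4,Z')+H(y_2\mid y_1,x_4,\tau_2)+H(\ell_3\mid y_2,x_4)\\&\preceq N-M-i+P_\eta+G .\end{aligned}$$

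Third, let $\mathcal C'=(\mathcal C,\ell_3,x_4)$. Then $(\mathcal C',[k'])$ determines $Z'$. Given $\mathcal C'$, the pairs $(x_3,[k])$ and $(x_3,[k'])$ determine each other, and $x_3$ is independent of $k$. Hence
$$H(x_3\mid\ell_3,Z')\succeq H(x_3,[k]\mid\mathcal C')-H([k'])\succeq(2L+h)-(L+u)=L+h-u .$$

Now (1) gives
$$H(y_2\mid Z)+2M-N-i\preceq a(N-M-i+P_\eta+G)+b(D+u-h)+B .$$
Substitute this in (6) and apply (4) to the resulting term $(1-a^2)G$. On the right, $i$ and $h$ then have the nonnegative coefficients $2+a-2a^2$ and $(1-a)b$, so we may replace both by $u$. This yields the *advanced inequality*
$$(3+2a-2a^2)M\preceq(1+a)(N+aP_\eta+B+bD)+(1-2a^2)w+(b+2+a-2a^2)u .$$
In case (ii) we have $a(3+2a-2a^2)=1+a$, and it becomes
$$M\preceq aN+(1-2a)w+a^2P_\eta+a(B+bD)+\Big(1-a+\frac{ab}{1+a}\Big)u.\tag{8}$$

### 2.4. Proof of Proposition 2

Put $B_0=\alpha\log A+\beta\log P$. Insert $w\preceq\log A+\kappa r$ and $D=r+u$ in (7) and (8). The terms in $r$ cancel by the choice of $b$. In case (i), using $a(2+a)=1$, we get
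$$(3+a)\Phi\preceq B+(2+a)B_0-\big((1+a)b-2+a\big)u .$$
In case (ii) we get
$$\Phi\preceq aB+(1-a)B_0-\Big((1-a)(b-1)-\frac{ab}{1+a}\Big)u .$$
The brackets multiplying $u$ are positive, because $b\ge0.378n>1.13$ in case (i) and $b\ge0.434n>2$ in case (ii). So in both cases there is a fixed $\gamma\in(0,1)$ with
$$\Phi\le\gamma B+(1-\gamma)B_0+O(1+\mathbb E\log\Lambda).\tag{9}$$

It remains to control $\Lambda$, by a version of Wolff's two-ends reduction. Take any law on $\mathcal I$, and let $\nu_\ell$ be the law of $t_x$ given $\ell$. Choose a dyadic interval $I\subset[0,1)$ of length at least $\delta$ that maximizes $\nu_\ell(I)|I|^{-\epsilon}$. Remove its mass and repeat. Let $J$ be the step at which $t_x$ is removed, and let $I$ be the interval used at that step.

Each step removes at least a fraction $\delta^\epsilon$ of the remaining mass, so $\mathbb EJ\le\delta^{-\epsilon}$. Thus $U=(J,|I|)$ has entropy at most $2\epsilon\Delta+C_\epsilon$. Given $U$, the interval $I$ is a function of $\ell$ and also a function of $x$. Conditioning on $(U,I)$ therefore lowers each of $M$ and $L$ by at most $H(U)$ on average, and does not increase $N$ on average. So for some value of $(U,I)$, the quantity $\Phi$ drops by at most $(1+b)H(U)$.

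For this conditioned law all times lie in $I$. With $\eta=|I|$, maximality gives $\nu_\ell(I')\le(|I'|/\eta)^\epsilon$ for dyadic $I'\subset I$ of length at least $\delta$. Hence $\mathbb E\log\Lambda=O_\epsilon(1)$. Apply (9) and take the supremum over the original law:
$$B\le\gamma B+(1-\gamma)B_0+O(\epsilon\Delta)+O_\epsilon(1).$$
Rearranging and renaming $\epsilon$ proves the proposition. ∎

## 3. Two-ends estimates

Fix $0<\epsilon_2\le\epsilon_1<1$. We call $\mathcal I$ a *two-ends set of density $\lambda\ge\delta$* if:

- each dyadic $\delta$-cube of $\mathbb R^{2n}$ contains $(\ell(0),v_\ell)$ for at most one of its lines;
- each of its lines has at least $\lambda/\delta$ incidences;
- at most a fraction $\delta^{\epsilon_2}$ of the incidences of a line lie in any time interval of length $\delta^{\epsilon_1}$.

Let $\mu(\mathcal I)$ be $\#\mathcal I$ divided by the number of points that occur in $\mathcal I$. This average multiplicity is subadditive when the lines are split into families.

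We write $X\lessapprox Y$ for $X\le C_{\epsilon_1,\epsilon_2}\delta^{-C\epsilon_1}Y$, where $C=C(n)$. In this section $\preceq$ allows the corresponding error $O(\epsilon_1\Delta)+O_{\epsilon_1,\epsilon_2}(1)$. Call $(c,s)$ *admissible* if every two-ends set satisfying (P) obeys
$$\mu(\mathcal I)\lessapprox P^c\delta^{-n}(\lambda\delta^{-2})^{-s/2}.\tag{10}$$

**Theorem 3.** The pair $(1,s_n)$ is admissible for $n\ge3$. The pair $(c_n,(2-\sqrt2)n)$ is admissible for $n\ge7$.

*Proof.* We may assume that $\delta$ is small. For the uniform law on a two-ends set,
$$M\ge\log\mu(\mathcal I),\qquad D\le\log(1/\lambda).$$
We use Section 2 with $\eta=1$, so $u=D$. The two-ends condition gives $\mathbb E\log\Lambda\lesssim\epsilon_1\Delta+1$, and the separation of the lines gives $w\preceq0$.

We also use the following refinement. Suppose a subset holds a fraction $\zeta\ge\delta^{\epsilon_2/4}$ of $\mathcal I$. Delete the lines that kept less than a fraction $\zeta/2$ of their incidences. At least half of the subset remains. It is a two-ends set of density $\gtrapprox\lambda$, with $\epsilon_2$ halved.

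**Step 1: obtaining (A).** We have $N+2L=H(x_1,\ell_1,y_1)\preceq2H(x)$, so $2M\preceq N$. This is Bourgain's bush bound [4]: $\mu\lessapprox(\#\text{lines})^{1/2}$.

For a dyadic cube $\omega$ of side $\rho\delta$, let $\mathcal I_\omega$ consist of the incidences with slope in $\omega$. Call such an incidence *$\rho$-heavy* if its point has more than $W=\delta^{-C'\epsilon_1}(P\rho^n)^{1/2}$ incidences in $\mathcal I_\omega$.

Suppose that at least a fraction $\Delta^{-2}$ of $\mathcal I$ is $\rho$-heavy, and refine these incidences to a two-ends set $\mathcal I'$. Each $\mathcal I'_\omega$ has at most $P\rho^n$ lines and at most $\#\mathcal I_\omega/W$ points. The bush bound gives $\#\mathcal I'_\omega\lessapprox\delta^{C'\epsilon_1}\#\mathcal I_\omega$. Summing over $\omega$ gives a contradiction if $C'=C'(n)$ is large.

We may therefore delete the heavy incidences for all $O(\Delta)$ values of $\rho$ and refine. Then (A) holds with $\kappa=n/2$ and $A\lessapprox P^{1/2}$. By separation it also holds with $\kappa=n$ and $A\lesssim1$. Taking geometric means, it holds with
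$$\kappa=n(1-\vartheta/2),\qquad A\lessapprox P^{\vartheta/2},\qquad 0\le\vartheta\le1 .$$

**Step 2: the second pair.** Let $a=\sqrt2-1$. Proposition 2(i) gives $b=n(1-a-a\vartheta/2)$ and $B\preceq(a\vartheta/2+a^2)\log P$. Since $N\preceq\log P+n\Delta$, (7) gives
$$(3+a)(M-n\Delta)\preceq(2+a\vartheta/2)\log P-2n\Delta+(2b+2-a)D .$$
Choose $a\vartheta=1-2a+(2-a)/n$. Then $\vartheta\le1$ for $n\ge7$, and $2b+2-a=n$. Dividing by $3+a$ gives (10) with $c=c_n$ and $s=(2-\sqrt2)n$.

**Step 3: the advanced bound.** For the first pair, subadditivity lets us assume $P=1$. Take $\vartheta=1$, so that $B\preceq0$ in both cases of Proposition 2.

Let $\mathrm K(g,s)$ denote the bound $\mu\lessapprox\lambda^{-g}\delta^{s-n}$. The valid pairs $(g,s)$ form a convex set. Since $\lambda\lesssim1$, the bound $\mathrm K(g,s)$ with $2g\le s$ makes $(1,s)$ admissible.

For $n\ge5$, (8) gives
$$M\preceq an\Delta+\Big(1-a+\frac{a(2+a)}{1+a}\,b\Big)D,\qquad \frac{a(2+a)}{1+a}\,b=(0.29995\ldots)n.$$
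Thus we have
$$\mathrm K(0.3n+0.6,\ 0.5969n).\tag{11}$$

**Step 4: localizing the angle.** For each point $x$, choose a dyadic cube $\omega_x$ of side in $[\delta,1]$ that maximizes
$$\#\{\ell:(\ell,x)\in\mathcal I_\omega\}\cdot\operatorname{side}(\omega)^{-\epsilon_2/10}.$$
Keep the incidences with $v_\ell\in\omega_x$, and pigeonhole a common side $\phi$. The resulting set $\mathcal I'$ holds a fraction $\zeta\gtrsim\delta^{\epsilon_2/10}/\Delta$ of $\mathcal I$.

Repeatedly delete lines left with less than a fraction $\zeta/4$ of their incidences in $\mathcal I$, and points left with less than a quarter of their incidences in $\mathcal I'$. At least half of $\mathcal I'$ survives. It splits according to $\omega_x$ into two-ends sets with disjoint lines and disjoint points. Pass to the one with the largest $\mu$, and give it the uniform law. Then
$$N+\log(1/\phi)\le n\Delta .\tag{12}$$

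At each point, a dyadic subcube of side $\phi'\ge\delta$ contains at most a fraction $4(\phi'/\phi)^{\epsilon_2/10}$ of the slopes. Two lines share $O(1/\max(|v_1-v_2|,\delta))$ points. Hence $H(y_1\mid\ell_1,\ell_2)\preceq\log(1/\phi)$.

**Step 5: the hairbrush.** We use an entropy form of Córdoba's planar argument. Let $(\ell_2',y_1')$ be a conditionally independent copy of $(\ell_2,y_1)$ given $(\ell_1,x_2)$. Enlarge $\Lambda$ to be at least $1/|t_2-\tau_1'|$.

Both $(t_2-\tau_1)(v_2-v_1)$ and $(t_2-\tau_1')(v_2'-v_1)$ equal $\bar x_2-\ell_1(t_2)+O(\delta)$. So $v_2'$ lies within $O(\Lambda\delta)$ of $v_1+\mathbb R(v_2-v_1)$. Let $\psi$ be the dyadic size of $\max(|v_2-v_2'|,\delta)$; it takes $O(\Delta)$ values. Given $\ell_1,\ell_2,\psi$, there are $O(\Lambda^n\psi/\delta)$ choices for $\ell_2'$, and then $O(1/\psi)$ choices for $x_2$. Therefore
$$L+H(\ell_2\mid\ell_1,x_2)=H(x_2,\ell_2'\mid\ell_1,\ell_2)\preceq\Delta .$$
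Since $H(\ell_1,y_1,\ell_2,x_2)=N+M+2L$, we conclude that
$$H(\ell_1,x_2)\succeq N+M+2L-D-\log(1/\phi).\tag{13}$$
The left side is at most $N+H(x)$. By (12), $2M\preceq(n-1)\Delta+2D$. This is Wolff's bound [20],
$$\mathrm K\big(1,\tfrac{n+1}2\big).\tag{14}$$

**Step 6: conditioning on $[z]$ alone.** Let $a=\sqrt2-1$, so that $2b=(2-3a)n$. By (3), $H(\ell_1\mid[z])\preceq H(x)$. By (5), $H(x_1\mid\ell_1,[z])\succeq L-D$.

By (2), $(x_1,x_2,[\theta])$ determines $[z]$. Given $(x_1,\ell_1,y_1,\ell_2,x_2)$, the variable $[\theta]$ determines $y_2$, so its conditional entropy is $\succeq L$. Also $H([\theta])\preceq\Delta$. Using (13),
$$\begin{aligned}H(\ell_1\mid x_1,[z])&\succeq H(\ell_1,x_1,x_2,[\theta])-2H(x)-\Delta\\&\succeq H(\ell_1,x_2)+2L-2H(x)-\Delta\\&\succeq3M-N+\Delta-3D-\log(1/\phi).\end{aligned}$$
Now (1) and (12) give
$$(3+a)M\preceq\big((1+a)n-1+a\big)\Delta+(3-a+2b)D.$$
This is
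$$\mathrm K\Big(\frac{3-a+(2-3a)n}{3+a},\ (2-\sqrt2)n+3-2\sqrt2\Big).\tag{15}$$

**Step 7: the values of $s_n$.** For $n\ge10$, the pair in (15) satisfies $2g\le s$. For $4\le n\le9$, take the convex combination of (14) and (15) with $2g=s$. The tabulated $s_n$ is the resulting $s$, rounded down.

For $n\ge10$, we may also combine (11) with (14), giving (14) the weight $\frac{0.0031n+1.2}{0.5031n-0.3}$. Then $2g=s$ and
$$s\ge0.5969n-0.2(0.0031n+1.2)\ge0.596n-0.24 .$$

For $n=3$ we quote two bounds for the average multiplicity of direction-separated $\delta$-tubes in $\mathbb R^4$ with shadings of density $\sim\lambda$.

- The Katz–Zahl maximal estimate at dimension $3.049$ [13] gives $\mu\lesssim_\epsilon\lambda^{-2.049}\delta^{-0.951-\epsilon}$.
- Suppose each ball of radius $\rho\ge\delta$ contains at most a fraction $C_1\rho^{\varsigma}$ of each shading. Then $\mu\lesssim_{\epsilon,\varsigma}C_1^{C/\varsigma}\lambda^{-3/4}\delta^{-1-\epsilon}$. This is the Wang–Wu hairbrush estimate [18], in the form of [15, Lemma 2].

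Split our lines into $O(\Delta)$ classes of comparable density. The second bound applies with $\varsigma=\epsilon_2$ and $C_1\sim\delta^{-\epsilon_1\epsilon_2}$. We obtain $\mathrm K(2.049,2.049)$ and $\mathrm K(\frac34,2)$. The weights $0.19$ and $0.81$ give $\mathrm K(1,2.009)$. ∎

## 4. From incidences to restriction

Theorem 1 follows from Theorem 3 and the next proposition.

**Proposition 4.** If $(c,s)$ is admissible, with $\frac12\le c\le1$ and $s>0$, then $\mathrm R(\Gamma)$ holds for
$$\Gamma=2(n-m)+\frac{s-(n-m)}c .$$

### 4.1. Wave packets and refined decoupling

Let $\|f\|_{(R)}^2$ be the supremum of the averages of $|f|^2$ over cubes of side $R^{-1/2}$. A partition of unity and Fourier series give the standard decomposition
$$f=\sum_Ta_T\varphi_T,\qquad\varphi_T(\xi)=R^{n/2}\varphi\big(R^{1/2}(\xi-\xi_T)\big)e^{-2\pi ix_T\cdot\xi}.$$
Here $\varphi$ is a fixed bump function, and $\xi_T$ and $x_T$ run over lattices of spacing $\sim R^{-1/2}$ and $\sim R^{1/2}$. We have
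$$\sum_T|a_T|^2\lesssim R^{-n/2}\|f\|_2^2,\qquad\sum_{T:\,\xi_T=\xi}|a_T|^2\lesssim R^{-n}\|f\|_{(R)}^2.\tag{16}$$
Any subsum $f'=\sum'a_T\varphi_T$ satisfies $\|f'\|_2^2\lesssim R^{n/2}\sum'|a_T|^2$, and $\|f'\|_{(R')}\lesssim\|f\|_{(R)}$ for $R'\le R$. With $d_T(x,t)=|x-x_T+t\nabla Q(\xi_T)|$, we have for every $j$
$$|E\varphi_T|\lesssim_j(1+|t|/R)^j(1+R^{-1/2}d_T)^{-j}.$$

Put $q=2+\frac4{n-m}$. We use the following theorem of Bourgain and Demeter [5]. Suppose the functions $F_\tau$ have Fourier supports in the $O(\rho^2)$-neighbourhood of the graph of $Q$, above boundedly overlapping cubes $\tau$ of side $\sim\rho$ in a bounded region. Then
$$\Big\|\sum F_\tau\Big\|_q\lesssim_\epsilon\rho^{-m(1/2-1/q)-\epsilon}\Big(\sum\|F_\tau\|_q^2\Big)^{1/2}.\tag{17}$$

From now on $\epsilon_1$ is small and $\delta\sim R^{-1/2+\epsilon_1}$ is dyadic. The next lemma is the mixed-signature form of refined decoupling [9]. A version is stated in [2]; we include a proof.

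**Lemma 5.** Let $\mathbb T$ be a set of $R^{O(1)}$ packets with $|a_T|\le\mathsf a$. Suppose each point of $X\subset[0,R)^d$ satisfies $d_T\le\delta R$ for at most $\mu$ of them, where $\mu\ge1$. Then
$$\int_X\Big|\sum_{\mathbb T}a_TE\varphi_T\Big|^q\lessapprox(R^{m/2}\mu)^{q/2-1}\,\mathsf a^q\,\#\mathbb T\,R^{n/2+1}.$$

*Proof.* Let $F_T=\chi(t/R)a_TE\varphi_T$, where $\chi$ is Schwartz, $|\chi|\ge1$ on $[0,1]$, and $\hat\chi$ has compact support. Take a dyadic $K_0\sim R^{\epsilon_1/10}$ and set $w_T=(1+d_T/(K_0^2R^{1/2}))^{-j}$. For each dyadic cube $\tau$ containing some $\xi_T$, put
$$F_\tau=\sum_{\xi_T\in\tau}F_T,\qquad W_\tau=\sum_{\xi_T\in\tau}w_T,\qquad\mathcal J(\tau)=\int|F_\tau|^qW_\tau^{1-q/2}.$$
For $j=j(\epsilon_1)$ large, $W_\tau\lesssim\mu$ on $X$. So it suffices to estimate $\mathcal J$ on unit cubes.

Let $\tau$ have side $\rho$ and centre $\xi_\tau$, with subcubes $\tau'$ of side $\rho/K_0\ge R^{-1/2}$. Tile space by translates $\Box$ of
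$$\{|x+t\nabla Q(\xi_\tau)|_\infty\le K_0^2/\rho,\ \ |t|\le K_0^2/\rho^2\}.$$
Let $\chi_\Box$ be an adapted Schwartz function, with $|\chi_\Box|\ge1$ on $\Box$ and Fourier support in the dual box. Parabolic rescaling, (17) and Hölder's inequality give
$$\int_\Box|F_\tau|^q\lesssim K_0^{m(q/2-1)+\epsilon_1}\,W_\tau(c_\Box)^{q/2-1}\sum_{\tau'}W_{\tau'}(c_\Box)^{1-q/2}\|\chi_\Box F_{\tau'}\|_q^q,$$
where $c_\Box$ is the centre of $\Box$.

For $\xi_T\in\tau$, the weight $w_T$ changes by a factor $O((1+l)^j)$ between points $l$ tiles apart. The decay of $\chi_\Box$ absorbs this. Dividing by $W_\tau(c_\Box)^{q/2-1}$ and summing over tiles gives
$$\mathcal J(\tau)\lesssim K_0^{m(q/2-1)+\epsilon_1}\sum_{\tau'}\mathcal J(\tau').$$

Iterate $O(1/\epsilon_1)$ times, until the side is less than $K_0R^{-1/2}$. The total loss is $\lessapprox R^{(m/2)(q/2-1)}$. For the final cubes, $W_\tau\lessapprox1$ and $|F_\tau|\lesssim\mathsf aW_\tau(1+|t|/R)^{-1}$. Hence $\sum\mathcal J(\tau)\lessapprox\mathsf a^q\#\mathbb T\,R^{n/2+1}$. ∎

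### 4.2. Proof of Proposition 4

Let $p=2+4/\Gamma$ and $0<\epsilon<1$. We prove by induction on dyadic $R$ that
$$\int_{[0,R)^d}|Ef|^p\le C_\epsilon R^\epsilon\|f\|_2^2\,\|f\|_{(R)}^{p-2}\tag{18}$$
for $f$ supported in $B(0,2+CR^{-1/2})$. With $C$ large, this margin lets us apply the hypothesis to sums of packets at any scale below $R/4$. By modulation, (18) applies to all translates of the cube. It is trivial for bounded $R$.

Take $\epsilon_1$ small in terms of $\epsilon$, and put $\epsilon_2=\epsilon\epsilon_1/2$. Normalize $\|f\|_{(R)}=1$. Then $\|f\|_2^2\ge R^{-n/2}$, so errors bounded by large negative powers of $R$ can be ignored.

**Pigeonholing.** Discard the packets with $|x_T|\gg R$ or with negligible coefficients. Divide $[0,R)^d$ into *cells* of side $\delta R$. At a cost of $(\log R)^C$, we may restrict to:

- a set $\mathbb T$ of packets with $|a_T|\sim\mathsf a$, whose sum we call $f_{\mathbb T}$;
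- a set $\mathcal Q$ of cells on which the integrals of $|Ef_{\mathbb T}|^p$ agree within a factor 2.

By (16), each frequency carries at most $P$ packets, where $P\sim\mathsf a^{-2}R^{-n}$ and $P\ge1$.

After scaling by $1/R$, identify each cell with its lower corner and each $T$ with the line $x_T/R-t\nabla Q(\xi_T)$. If $C_0$ is large, then $d_T>\delta R$ on every cell not incident to $T$, so the packet is negligible there. The lines split into $\lessapprox1$ families that are separated as in Section 3. Each family satisfies (P) with a constant $\lessapprox P$.

**Local and non-local pairs.** Let $K$ be the largest dyadic number not exceeding $\delta^{-\epsilon_1}$. Cut $[0,R)^d$ into $K$ time slabs $S$ of equal thickness. For dyadic $\nu\ge1$, say that $(T,S)$ has *type $\nu$* if the number of cells of $\mathcal Q$ in $S$ incident to $T$ lies in $[\nu,2\nu)$. Call this pair *local* if $T$ has fewer than $4\delta^{-\epsilon_2}$ slabs of that type.

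Let $\mathcal I_\nu$ be the set of incidences coming from non-local pairs of type $\nu$. On each separated family it is a two-ends set of density $\lambda=\nu\delta$. By (10),
$$\#\mathcal I_\nu\lessapprox\mu_\nu\,\#\mathcal Q,\qquad\mu_\nu:=P^cR^{n/2}(\lambda R)^{-s/2}.$$
There are $O(\log R)$ types. By Markov's inequality, at least half of the cells in $\mathcal Q$ have $\lessapprox\mu_\nu$ incidences in $\mathcal I_\nu$ for every $\nu$. Call these cells *good*. It suffices to integrate over them.

Consider a good cell lying in a dyadic cube $\Omega\subset S$ of side $R/K$. On this cell, up to a negligible error,
$$Ef_{\mathbb T}=Ef_\Omega+\sum_\nu Ef_{S,\nu}.$$
Here $f_\Omega$ is the sum of the packets that are incident to a cell in $\Omega$ and have $(T,S)$ local. The function $f_{S,\nu}$ is the sum of those with $(T,S)$ non-local of type $\nu$.

**The local part.** Each packet occurs in $O(\delta^{-\epsilon_2}\log R)$ of the functions $f_\Omega$. By induction, their total contribution, including the pigeonholing losses, is at most
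$$C(\log R)^C\delta^{-\epsilon_2}K^{-\epsilon}\,C_\epsilon R^\epsilon\|f\|_2^2.$$
For large $R$ this is at most $\frac12C_\epsilon R^\epsilon\|f\|_2^2$.

**The non-local part.** Fix $S$ and $\nu$. Let $F=Ef_{S,\nu}$, and let $X$ be the union of the good cells in $S$. On each cell keep only the incident packets, and apply Plancherel at each time. Each packet is counted at most $2\nu$ times, so
$$\int_X|F|^2\lesssim\nu\delta R\,\|f\|_2^2=\lambda R\,\|f\|_2^2 .$$
Lemma 5 and (16) give
$$\int_X|F|^q\lessapprox(R^{n/2}\mu_\nu\mathsf a^2)^{\frac2{n-m}}\|f\|_2^2\sim\big(P^{c-1}(\lambda R)^{-s/2}\big)^{\frac2{n-m}}\|f\|_2^2 .$$
The triangle inequality gives
$$\sup_X|F|\lessapprox\mathsf a\mu_\nu\sim P^{c-1/2}(\lambda R)^{-s/2}.$$

For a dyadic height $y$, put
$$V=y^2\,\big|X\cap\{y\le|F|<2y\}\big|\,/\,\|f\|_2^2.$$
The first bound says $V\lesssim\lambda R$. The other two then imply
$$y^2V^{(n-m+s)/2}\lessapprox P^{c-1},\qquad y^2V^s\lessapprox P^{2c-1}.$$
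Take the geometric mean with weights $(2c-1)/c$ and $(1-c)/c$. The powers of $P$ cancel, leaving $y^2V^{\Gamma/2}\lessapprox1$. Equivalently, $y^{p-2}V\lessapprox1$.

Sum over the $O(\log R)$ relevant heights, the types and the slabs. The non-local part contributes at most $C_{\epsilon_1,\epsilon_2}R^{C\epsilon_1}\|f\|_2^2$. Choosing $C\epsilon_1<\epsilon$, and then $C_\epsilon$ large, closes the induction and proves (18).

**Conclusion.** Let $\|f\|_p=1$. The parts of $f$ where $|f|<R^{-C}$ or $|f|>R^C$ have negligible $L^1$ norm. Split the rest into $O(\log R)$ dyadic level sets of $|f|$. Each piece $f'$ satisfies $\|f'\|_2^2\|f'\|_\infty^{p-2}\lesssim1$, so (18) gives the required estimate at the exponent $p$. Larger exponents follow by interpolation with the trivial $L^\infty$ bound. ∎
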